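\documentclass{elsart}
\usepackage{amsmath,amssymb}
\newcommand{\im}{{\rm i}}
\newcommand{\ee}{{\rm e}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tj}{\tilde{\jmath}}

\begin{document}
\begin{frontmatter}
\title{Quasi-Long-Range Order and the Effects of Vortices in the Gauge Glass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the two-dimensional gauge glass has a Kosterlitz-Thouless phase on the Nishimori line: at large inverse temperature $K$, the spin correlation lies between two powers of the distance. For the cosine interaction, both exponents are $1/(\pi K)+1/(2\pi K^2)+O(K^{-3})$. For the Villain model, the decay is strictly faster than the spin wave prediction at every $K$, and both exponents are $1/(\pi K)+\exp\{-\pi^2K/4+o(K)\}$. Vortices therefore do affect a gauge invariant correlation function on the Nishimori line, and the exponential order of their effect is determined exactly.
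\end{abstract}
\end{frontmatter}

\section{Introduction}

The gauge glass is the $XY$ model with a quenched random phase shift on each bond. It describes magnets with random Dzyaloshinskii-Moriya interactions \cite{RSN} and disordered Josephson arrays \cite{GK}. In two dimensions the basic question is whether the power-law correlations of the Kosterlitz-Thouless (KT) phase survive the disorder. Rubinstein, Shraiman and Nelson \cite{RSN} predicted that they survive weak disorder at intermediate temperatures, and later renormalization group studies extended this phase to low temperatures \cite{NSKL,CD}. Korshunov \cite{Ko} and Mudry and Wen \cite{MW} questioned its stability, whereas the simulations of Alba, Pelissetto and Vicari \cite{APV} support it.

Proofs of a KT phase are available for unfrustrated systems. Fr\"ohlich and Spencer \cite{FS} treated the pure models. For the pure Villain model, Garban and Sep\'ulveda \cite{GSe} showed that vortices raise the exponent above its spin wave value, and Park and Wu \cite{PW} obtained sharp low-temperature asymptotics. Dario, van Engelenburg and Garban treated diluted lattices \cite{DG,DEG}. These works do not cover random phase shifts.

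Gauge symmetry gives another approach, which applies on the Nishimori line \cite{ON,N02}. Hamasaki and Nishimori \cite{HN} found that the spin wave approximation is exact there for several gauge invariant functions of the Villain model. They concluded that vortices can be neglected in gauge invariant quantities on this line. Abbe, Massouli\'e, Montanari, Sly and Srivastava \cite{AMMSS} and Garban and Spencer \cite{GSp} later proved long-range order on the line in three or more dimensions. In two dimensions long-range order is absent \cite{AMMSS}, and to our knowledge no power-law lower bound has been proved for the gauge glass.

In this paper we prove such a bound and determine the size of the vortex contribution. Section 2 recalls the models and their gauge symmetry. In Section 3 we define the correlation function, state the results and derive the upper bounds. Section 4 proves the lower bound by locating vortices scale by scale. Section 5 compares the results with those of Ref.~\cite{HN}.

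\section{General properties}

\subsection{Gauge glass}

We orient each bond $e=(y,z)$ of the square lattice and write $(d\theta)_e=\theta_y-\theta_z$. Let $w$ be an even, positive, continuous probability density on the circle. In a finite box $\Lambda$ with free boundaries, the Boltzmann weight is
\begin{equation}
\prod_e w\big((d\theta)_e-A_e\big).
\end{equation}
On the Nishimori line the shifts $A_e\in(-\pi,\pi]$ are independent and have the same density $w$. The cosine model and the Villain model are given, respectively, by
\begin{equation}
w(t)\propto \ee^{K\cos t},\qquad
w(t)\propto\sum_{n\in\mathbb Z}\ee^{-K(t-2\pi n)^2/2}.
\end{equation}
This is the case $K_p=K$ of Ref.~\cite{HN}, where $K_p$ is the parameter of the disorder. Thermal and disorder averages are written $\langle\cdots\rangle_A$ and $[\cdots]$.

Bonds and plaquettes are located at their centres, and distances are measured in the maximum norm. For lattice fields, $(\cdot,\cdot)$ and $\|\cdot\|$ are the $\ell^2$ product and norm. For random variables, $\|\cdot\|_p$ is the $L^p$ norm. The letter $c$ denotes positive absolute constants.

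\subsection{Gauge transformation}

We use gauge symmetry in its Bayesian form \cite{Iba,AMMSS}. Take independent uniform angles $\phi_y$, independent of $A$, and set
\begin{equation}
Y=A+d\phi\pmod{2\pi},\qquad S=\ee^{\im(\phi_0-\phi_x)}.
\end{equation}
Let $\Ex$ and $\Prob$ refer to the joint law. Given the values $Y_\Lambda$ in the box, $\phi$ has density proportional to $\prod_e w((d\phi)_e-Y_e)$. This is the Gibbs measure with shifts $Y$, so
\begin{equation}
\Ex(S\,|\,Y_\Lambda)=\langle\ee^{\im(\theta_0-\theta_x)}\rangle_Y
=S\,\langle\ee^{\im(\theta_0-\theta_x)}\rangle_A .
\label{bayes}
\end{equation}
For the same reason, the gauge invariant field $d\theta-A$ has, under $[\langle\cdots\rangle]$, the law of $d\phi-Y=-A$. Thus, for bounded periodic functions $h_e$ \cite{GSp},
\begin{equation}
\Big[\Big\langle\prod_e h_e\big((d\theta)_e-A_e\big)\Big\rangle_A\Big]
=\prod_e\int_{-\pi}^{\pi}h_e(t)\,w(t)\,{\rm d}t .
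\label{iid}
\end{equation}

\section{Gauge invariant correlation function}

\subsection{Definitions}

We study the gauge invariant function
\begin{equation}
C_\Lambda(x)=\Big[\big|\langle\ee^{\im(\theta_0-\theta_x)}\rangle_A\big|^2\Big]
=\Ex\big|\Ex(S\,|\,Y_\Lambda)\big|^2 .
\label{defC}
\end{equation}
By eqn (\ref{bayes}) it equals the ordinary spin correlation $[\langle\cos(\theta_0-\theta_x)\rangle_A]$, a known property of the line \cite{ON}. Jensen's inequality shows that $C_\Lambda(x)$ increases with $\Lambda$, so it has an infinite-volume limit $C(x)$. We define
\begin{equation}
\eta_-=\liminf_{|x|\to\infty}\frac{-\log C(x)}{\log|x|},\qquad
\eta_+=\limsup_{|x|\to\infty}\frac{-\log C(x)}{\log|x|}.
\end{equation}
By a KT phase we mean $0<\eta_-\le\eta_+<\infty$.

For small $K$ the decay is exponential, by the percolation argument of Ref.~\cite{AMMSS}. Indeed, when $w\ge 3/(8\pi)$, each $A_e$ can be drawn uniformly with probability $3/4$ and from another density otherwise. Given these choices and $Y$, the mean of $S$ vanishes unless bonds of the second kind join $0$ to $x$. Counting paths shows that this has exponentially small probability.

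\subsection{Spin wave approximation}

Let $j=dg$ be the unit electric current between $0$ and $x$, so that $(j,d\theta)=\theta_0-\theta_x$ for finitely supported $\theta$. Let $D$ denote the distance from $\{0,x\}$. The asymptotics of the lattice Green function \cite{LL} give
\begin{equation}
R\equiv\|j\|^2=g_0-g_x=\frac1\pi\log|x|+O(1),\qquad
|j_e|\le\frac{c}{1+D(e)} .
\label{green}
\end{equation}
In particular $\sum_e j_e^4\le c$. The resistance $R$ is at least $1/2$, with equality for neighbours. The unit current of a free box is bounded by $1$ and converges to $j$ in $\ell^2$ as the box grows \cite{LP}. In finite-volume calculations, $j$, $g$ and $R$ refer to the box.

The spin wave approximation replaces $w$ by a non-periodic Gaussian of variance $1/K$. It gives $C_{\rm sw}(x)=\ee^{-R/K}$, with exponent $1/(\pi K)$.

Our results for the periodic models are as follows. For the cosine model, $\eta_->0$ at every $K>0$, and
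\begin{equation}
\eta_\pm=\frac1{\pi K}+\frac1{2\pi K^2}+O(K^{-3})\qquad(K\to\infty).
\label{mainXY}
\end{equation}
For the Villain model, $\eta_->1/(\pi K)$ at every $K>0$, and
\begin{equation}
\eta_\pm=\frac1{\pi K}+\exp\Big\{-\frac{\pi^2}{4}K+o(K)\Big\}\qquad(K\to\infty).
\label{mainV}
\end{equation}
In particular, both models have a KT phase for large $K$. The rest of this section bounds $\eta_-$ from below, and Section 4 bounds $\eta_+$ from above.

\subsection{Cosine model}

The complex translation $\theta\to\theta+\im\tau g$ of McBryan and Spencer \cite{MS} gives
\[
\big|\langle\ee^{\im(\theta_0-\theta_x)}\rangle_A\big|
\le\ee^{-\tau R}\Big\langle\exp\sum_eK(\cosh\tau j_e-1)\cos\big((d\theta)_e-A_e\big)\Big\rangle_A .
\]
We square this, use $\langle h\rangle^2\le\langle h^2\rangle$, and average by eqn (\ref{iid}). In terms of the modified Bessel functions,
\[
C_\Lambda(x)\le\ee^{-2\tau R}\prod_e\frac{I_0\big(K+2K(\cosh\tau j_e-1)\big)}{I_0(K)} .
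\]
Choose $\tau=I_0(K)/(KI_1(K))$. The logarithm of the factor for $e$ is then $\tau j_e^2+O_K(j_e^4)$. Hence $C(x)\le\exp\{-\tau R+O_K(1)\}$, and
\begin{equation}
\eta_-\ge\frac{I_0(K)}{\pi KI_1(K)}=\frac1{\pi K}+\frac1{2\pi K^2}+O(K^{-3}).
\label{upXY}
\end{equation}

\subsection{Villain model}

Here $A=\xi$ modulo $2\pi$, where the $\xi_e$ are independent centred Gaussians of variance $1/K$. We work in a finite box and first separate the spin waves.

Put $z=(\xi,j)$ and $U=\phi_0-\phi_x+z$. The variables $z$, $\xi'=\xi-zj/R$ and $\phi'=\phi+zg/R$ (mod $2\pi$) are independent, because $\phi$ is uniform. Modulo $2\pi$ we have $Y=\xi'+d\phi'$ and $U=\phi'_0-\phi'_x$. Since $S=\ee^{\im U}\ee^{-\im z}$ and $z$ has variance $R/K$,
\begin{equation}
\Ex(S\,|\,Y_\Lambda)=\ee^{-R/2K}\,\Ex(\ee^{\im U}|\,Y_\Lambda).
\label{factor}
\end{equation}
The last factor is the contribution of the vortices.

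To bound it, take a set $\mathcal B$ of bonds and site functions $\psi^e$, $e\in\mathcal B$. Suppose that the fields $u^e=1_e-d\psi^e$ have disjoint supports and a common value $\|u^e\|^2=\lambda$, where $1_e$ is the indicator of $e$. Decompose $\xi=\xi''+\sum_{e\in\mathcal B}t_eu^e$ orthogonally, and put $\phi''=\phi-\sum_et_e\psi^e$ (mod $2\pi$). Then $\phi''$, $\xi''$ and the $t_e$ are independent, and $t_e$ is Gaussian with variance $1/(\lambda K)$. Modulo $2\pi$,
\[
Y=d\phi''+\xi''+\sum_{e\in\mathcal B}t_e1_e,\qquad
U=\phi''_0-\phi''_x+(\xi'',j)+\sum_{e\in\mathcal B}t_ej_e .
\]
Thus $Y$ is determined by $\phi''$, $\xi''$ and the $t_e$ modulo $2\pi$. Conditioning on these variables and using Jensen's inequality, we obtain
\[
\Ex\big|\Ex(\ee^{\im U}|\,Y_\Lambda)\big|^2\le\prod_{e\in\mathcal B}\Ex\cos\big(j_e(t-t')\big).
\]
Here $t$ has the law of $t_e$, and $t'$ is a conditionally independent copy given $t$ modulo $2\pi$. With $\rho$ the density of $t$, it follows that
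\begin{gather}
C_\Lambda(x)\le\exp\Big\{-\frac RK-P\sum_{e\in\mathcal B}(1-\cos2\pi j_e)\Big\},
\label{vbound}\\
P=\Prob(|t-t'|=2\pi)=2\int_{-\infty}^\infty\frac{\rho(t)\rho(t-2\pi)}{\sum_n\rho(t+2\pi n)}\,{\rm d}t>0 .
\notag
\end{gather}
For $\lambda K\ge1$ and $0\le t\le\pi$ the denominator is at most $3\rho(t)$. Hence
\begin{equation}
P\ge\frac23\int_\pi^{2\pi}\rho(t)\,{\rm d}t=\exp\Big\{-\frac{\pi^2\lambda}{2}K+o(K)\Big\}.
\label{Pbound}
\end{equation}

On the infinite lattice, the projection of $1_e$ on the gradients has squared norm $1/2$, the resistance between neighbours. So a finitely supported $\psi^e$ can make $\lambda$ as close to $1/2$ as we wish. Fix such a function and use its translates and rotations. For $M$ large enough there is an $M$-periodic set $\mathcal B$, with one horizontal and one vertical bond per cell, for which the supports are disjoint. One of its $M^2$ translates satisfies $\sum_{e\in\mathcal B}j_e^2\ge R/M^2$.

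We apply eqn (\ref{vbound}) to finite subsets of this translate, and let first the box and then the subsets grow. Since $1-\cos2\pi j_e\ge2\pi^2j_e^2-cj_e^4$, we find, for every $K>0$,
\begin{equation}
\eta_-\ge\frac1{\pi K}+\frac{2\pi P}{M^2}>\frac1{\pi K}.
\end{equation}
The period $M$ does not depend on $K$. Using eqn (\ref{Pbound}) and then letting $\lambda\to1/2$, we conclude that
\begin{equation}
\liminf_{K\to\infty}\frac1K\log\Big(\eta_--\frac1{\pi K}\Big)\ge-\frac{\pi^2}4 .
\label{upV}
\end{equation}

\section{Lower bound}

\subsection{Definitions}

In this section $w$ is general. Let $v=[A_e^2]$, and let $s$ satisfy
\begin{equation}
[\ee^{tA_e}]\le\ee^{st^2/2}\quad\text{for all real }t.
\label{subg}
\end{equation}
We prove the following statement. \emph{For every $a<\pi^2/4$ there is $s_0(a)>0$ such that, if $s\le s_0(a)$, then}
\begin{equation}
C(x)\ge c\,|x|^{-(v+\ee^{-a/s})/\pi}\quad\text{\emph{for all }}x\ne0.
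\label{lower}
\end{equation}

If $T$ is a function of finitely many $Y_e$ and $|T|=1$, then eqn (\ref{defC}) and the Schwarz inequality give
\begin{equation}
C(x)\ge|\Ex\,T\bar S|^2 .
\label{var}
\end{equation}
As in Refs.~\cite{AMMSS,GSp}, it therefore suffices to construct a good estimate $T$ of $S$. Those works average over paths, which requires three dimensions. We shall instead estimate the real flux
\[
b=\frac1{2\pi}\curl A
\]
through the plaquettes. The data $Y$ determine $b$ modulo $1$, and an integer error is a misplaced vortex. We remove such errors hierarchically. This idea is familiar from cluster decoders for discrete codes \cite{BH} and from the Ising case of Ref.~\cite{AMMSS}. The additional difficulty here is that an error cannot be read off locally. It must be detected against continuous noise and against the dipoles left at smaller scales.

For a plaquette function $f$, let $\nabla f$ be its difference across each bond, with signs such that $(\curl A,f)=(A,\nabla f)$. A field depending on $A$ has \emph{range} $L$ if each of its values depends only on the $A_e$ within distance $L$. It is \emph{odd} if it almost surely changes sign under $A\to-A$. A bounded odd field has mean zero.

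Fix $0<a<\pi^2/4$ and $\mu\ge20$, and set
\begin{equation}
L_0=\exp\frac{a}{40\mu s},\qquad L_{k+1}=L_k^{40},\qquad\text{so that }L_1^{-\mu}=\ee^{-a/s}.
\end{equation}
From now on $s$ is small in terms of $a$ and $\mu$ only. In Sections 4.2 and 4.3 we construct plaquette fields $\hat b_k$, $r_k$ ($k\ge0$) and bond fields $m_k$ ($k\ge1$) with three properties.
\begin{itemize}
\item[(i)] They are odd and have range $L_k$. Each $\hat b_k(p)$ is a function of finitely many $Y_e$.
\item[(ii)] The fields $r_k$ and $m_k$ are integer valued and bounded by $L_k$, and
\[
\hat b_k=b+\curl(m_1+\dots+m_k)+r_k .
\]
\item[(iii)] For all $p$ and $e$, $\Prob(r_k(p)\ne0)\le L_{k+1}^{-\mu}$ and $\Prob(m_k(e)\ne0)\le L_k^{1-\mu}$.
\end{itemize}
Thus the error of the estimate $\hat b_k$ consists of dipoles $m_1,\dots,m_k$ and of rare unpaired charges $r_k$.

For each $k$ the bonds can be divided into at most $L_k^3$ \emph{classes}, within which mutual distances exceed $2L_k$. The values of $m_k$ on one class are independent.

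\subsection{Vortices at the smallest scale}

Let $B$ be the square of plaquettes within distance $N$ of $p$, and $G_B$ its Dirichlet Green function. For a function $q$ on $B$, put
\[
\|q\|_B^2=(q,G_Bq)=\|\nabla G_Bq\|^2=\min\{\|E\|^2:\ \curl E=q\text{ on }B\}.
\]
Let $q$ be the integer function minimizing $\|b+q\|_B$. It is almost surely unique, because $b$ restricted to $B$ has a density. Define $\hat b_0(p)=b(p)+q(p)$ and $r_0(p)=q(p)$. The function $b+q$ depends only on $b$ modulo $1$. Moreover $\|q\|_B\le2\|b\|_B$ and $|b|\le2$. So (i) and (ii) hold for fixed $N$ and small $s$.

A given $q$ can be the minimizer only if $(b,G_Bq)\le-\|q\|_B^2/2$. Since $(b,G_Bq)=(A,\nabla G_Bq)/2\pi$, eqn (\ref{subg}) gives
\begin{equation}
\Prob(r_0(p)\ne0)\le\sum_{q:\,q(p)\ne0}\ee^{-\pi^2\|q\|_B^2/2s}
\le c_N\,\ee^{-\pi^2\nu_N/2s}\qquad(s\le1).
\label{first}
\end{equation}
Here $\nu_N$ is the least value of $\|q\|_B^2$ in the sum, and $c_N$ depends only on $N$.

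We claim that $\liminf_N\nu_N\ge1/2$. Otherwise a pointwise limit of minimizing fields gives a field $E$ on the whole lattice with $\|E\|^2<1/2$, whose curl $q$ is integer valued and nonzero. Then $\|q\|^2\le8\|E\|^2<4$. The total charge vanishes, since a fixed nonzero circulation around all large squares would force $\|E\|=\infty$. Hence $q$ consists of one charge $+1$ and one charge $-1$. By Thomson's principle, $\|E\|^2$ is at least the resistance between them on the dual lattice. This is at least $1/2$, a contradiction.

We fix $N$ with $\pi^2\nu_N/2>a$. Then eqn (\ref{first}) proves (iii) for $k=0$.

\subsection{Vortices at larger scales}

Suppose that the fields are constructed up to level $k$. Write $\ell=L_k$ and
\[
\beta=\hat b_k-r_k=\curl\Big(\frac A{2\pi}+m_1+\dots+m_k\Big).
\]

\emph{Test functions.}
Let $F$ be a nonempty set of at most $100$ plaquettes, and let $t$ be $\ell^6$ or $\ell^{12}$. At distance $u$ from $F$, define
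\[
f_{F,t}=\begin{cases}1,&u\le t,\\ 1-\log(u/t)/\log\ell,&t\le u\le t\ell,\\ 0,&u\ge t\ell.\end{cases}
\]
This function has Lipschitz constant $1/(t\log\ell)$. It is the maximum of at most $100$ logarithmic profiles, so $\|\nabla f_{F,t}\|^2\le c/\log\ell$. We first show that
\begin{equation}
\Prob\big(|(\beta,f_{F,t})|\ge1/4\big)\le\ell^{-H},\qquad H=1600\mu+3400 .
\label{test}
\end{equation}

Let $h$ be a finitely supported bond field with $|h_e|\le\ell^{-5}$. For $1\le i\le k$ the variable $L_i^4m_i(e)h_e$ is centred and bounded by $1$. The inequality $\ee^y\le1+y+y^2$ for $|y|\le1$ then gives
\[
\Ex\exp\{L_i^4m_i(e)h_e\}\le\exp\{L_i^{11-\mu}h_e^2\}.
\]
Apply H\"older's inequality with exponent $2$ for $A$ and exponent $L_i^4$ for each class of level $i$. The reciprocals sum to at most $1/2+\sum_iL_i^{-1}\le1$. We obtain
\[
\Ex\exp\Big(\frac A{2\pi}+\sum_{i\le k}m_i,\ h\Big)\le\ee^{\bar s\|h\|^2},\qquad
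\bar s=s+\sum_{i\ge1}L_i^{7-\mu}.
\]
The choice $h=\pm8H(\log\ell)\nabla f_{F,t}$ is allowed when $\ell\ge8H$. By Markov's inequality, the probability in eqn (\ref{test}) is at most $2\ell^{-2H+cH^2\bar s}$. Since $\bar s\to0$ as $s\to0$, eqn (\ref{test}) holds uniformly in $k$.

\emph{Construction.}
A \emph{$u$-cluster} of a set is a connected component when points at distance at most $u$ are joined. Choices are made in lexicographic order. The next level is defined in three steps.
\begin{enumerate}
\item Mark a plaquette $p$ if $|(\hat b_k,f_{F,\ell^6})|>1/2$ for some $F$ all of whose points are within $\ell^8$ of $p$.

\item In each $2\ell^{13}$-cluster $\Gamma$ of marked plaquettes with diameter at most $\ell^{14}$, choose a maximal subset $F_\Gamma$ with mutual distances greater than $4\ell^8$. If $|F_\Gamma|\le100$, let $Q_\Gamma$ be the integer nearest to $(\hat b_k,f_{F_\Gamma,\ell^{12}})$, with ties rounded towards zero. If also $|Q_\Gamma|\le\ell^4$, place the charge $Q_\Gamma$ at the first point of $\Gamma$. Let $q$ be the field of all charges so placed, and set $\hat b_{k+1}=\hat b_k-q$.

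\item Take each $2\ell^{14}$-cluster of $\supp r_k\cup\supp q$ which has diameter at most $\ell^{15}$ and on which $r_k-q$ sums to zero. Transport its charges to its first point along shortest dual paths. This writes the restriction of $r_k-q$ to the cluster as the curl of an integer bond field. Let $m_{k+1}$ be the sum of these fields, and set $r_{k+1}=r_k-q-\curl m_{k+1}$.
\end{enumerate}
Steps 1 and 2 use only $\hat b_k$, and hence only $Y$. Step 3 serves only the analysis. Under $A\to-A$ the marks and clusters are unchanged and all charges change sign, so the new fields are odd. We also have
\[
|r_{k+1}|\le2\ell^4,\qquad |m_{k+1}|\le2\ell^4(2\ell^{15}+2)^2\le\ell^{40}.
\]

Fix a plaquette or a bond, and let $W$ be the set of plaquettes within $\ell^{16}$ of it, so that $|W|\le\ell^{33}$. The values of $q$, $r_{k+1}$ and $m_{k+1}$ at this location are determined by $r_k$ on $W$ and by the numbers $(\beta,f_{F,t})$ with $F\subset W$. This proves (i) and (ii).

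\emph{Removal of sparse charges.}
Call $W$ \emph{good} if the following two conditions hold.
\begin{itemize}
\item[(G1)] $|(\beta,f_{F,t})|<1/4$ for every test function with $F\subset W$.
\item[(G2)] $W\cap\supp r_k$ lies within distance $2\ell$ of a set $F_0$ of fewer than $100$ plaquettes.
\end{itemize}
We show that $r_{k+1}$ vanishes at the centre of a good $W$. By the locality just noted, we may set $r_k=0$ outside $W$ and replace the numbers $(\beta,f_{F,t})$ with $F\not\subset W$ by zero. Then $\sum_p|r_k(p)|\le c\ell^3$.

Call the $3\ell^7$-clusters of $F_0$ \emph{groups}. Each has diameter at most $\ell^8$. The charge of a group $F$ is the sum of $r_k$ within $2\ell$ of $F$, and it equals $(r_k,f_{F,\ell^6})$. By (G1), every point of a group with nonzero charge is marked. Conversely, a mark requires a test function whose support meets $\supp r_k$. So every marked plaquette is within $2\ell^8$ of $F_0$. It follows that each cluster $\Gamma$ has diameter at most $100(4\ell^8+2\ell^{13})\le\ell^{14}$, and that $|F_\Gamma|<100$. Each charged group lies in a single $\Gamma$.

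The function $f_{F_\Gamma,\ell^{12}}$ equals $1$ within $2\ell$ of $\Gamma$, and $0$ within $2\ell$ of any other marked cluster. By its Lipschitz bound, the neutral groups contribute at most $c\ell^3\cdot2\ell^8\cdot\ell^{-12}<1/4$ to $(r_k,f_{F_\Gamma,\ell^{12}})$. Together with (G1), this shows that $Q_\Gamma$ is exactly the total charge of the charged groups in $\Gamma$. In particular $|Q_\Gamma|\le\ell^4$.

Consequently $r_k-q$ is a sum of neutral pieces, one for each neutral group and one for each $\Gamma$. Each piece has diameter at most $2\ell^{14}$, so it lies in one cluster of step 3. Every such cluster is therefore neutral. Its diameter is at most $100(4\ell^8+2\ell^{14})\le\ell^{15}$, so step 3 removes it. Hence $r_{k+1}=0$ at the centre.

It remains to estimate the probabilities. By eqn (\ref{test}), (G1) fails with probability at most $2\ell^{3300-H}$. If (G2) fails, then $r_k\ne0$ at $100$ points of $W$ with mutual distances greater than $2\ell$. By independence this has probability at most $(\ell^{33-40\mu})^{100}$. Thus
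\[
\Prob(r_{k+1}(p)\ne0)\le2\ell^{3300-H}+\ell^{3300-4000\mu}\le\ell^{-1600\mu}=L_{k+2}^{-\mu}.
\]
If (G1) holds and $r_k=0$ on $W$, then $m_{k+1}=0$ at the centre. Therefore
\[
\Prob(m_{k+1}(e)\ne0)\le\ell^{33-40\mu}+\ell^{-1600\mu}\le L_{k+1}^{1-\mu}.
\]
This proves (iii) and completes the induction.

\subsection{Characteristic function}

The error of our estimate of $\phi_0-\phi_x$ will have variance of order $\log|x|$. A bound on the variance alone is then not enough for eqn (\ref{var}), and we need the following fact. Its proof follows the method of Heinrich \cite{He}.

\emph{Let $X_1,X_2,\dots$ be a finite sequence of real random variables such that $(X_l)_{l\le n}$ is independent of $(X_l)_{l\ge n+2}$ for every $n$. Suppose that $\|X_n\|_3\le\epsilon_n\le\epsilon_*$, where $\epsilon_*$ is a small absolute constant. Then}
\begin{equation}
\log\Big|\Ex\exp\Big(\im\sum_nX_n\Big)\Big|=-\frac12\Var\sum_nX_n+O\Big(\sum_n\epsilon_n^3\Big).
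\label{chain}
\end{equation}

We may centre the $X_n$, at the cost of doubling $\epsilon_n$. Put $\zeta_n=\ee^{\im X_n}-1$ and $Z_n=\Ex\prod_{l\le n}(1+\zeta_l)$. For $n\le0$ put $Z_n=1$ and $X_n=\epsilon_n=0$. Expand the product, and sort the terms containing $\zeta_n$ by their last run of consecutive factors. This gives
\[
Z_n=Z_{n-1}+\sum_{l=1}^n\Ex(\zeta_l\cdots\zeta_n)\,Z_{l-2}.
\]
The Schwarz inequality, applied to the even and the odd factors, gives $|\Ex(\zeta_l\cdots\zeta_n)|\le\epsilon_l\cdots\epsilon_n$. The ratios $z_n=Z_n/Z_{n-1}$ satisfy
\[
z_n-1=\sum_{l=1}^n\frac{\Ex(\zeta_l\cdots\zeta_n)}{z_{l-1}\cdots z_{n-1}} .
\]
By induction they are well defined and obey $|z_n-1|\le4\epsilon_n\le1/2$.

Let $\delta_n=\epsilon_{n-2}+\epsilon_{n-1}+\epsilon_n$. The terms with $l\le n-2$ sum to $O(\delta_n^3)$. In the other two terms the denominators are $1+O(\delta_n)$, and Taylor's formula applies to the numerators. Hence
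\[
\log z_n=-\tfrac12\Ex X_n^2-\Ex X_{n-1}X_n+O(\delta_n^3).
\]
Summation over $n$ proves eqn (\ref{chain}).

\subsection{Estimate of the phase difference}

Let $\gamma$ be the integer bond field of a shortest path between $0$ and $x$, with $(\gamma,d\theta)=\theta_0-\theta_x$. The field $j-\gamma$ is divergence free, so it equals $\nabla f^0$ for a plaquette function $f^0$. On the annulus $2|x|\le|p|\le4|x|$ we have $|\nabla f^0|\le c/|x|$. After adding a constant, $|f^0|\le c$ there. Multiply $f^0$ by a cutoff that falls linearly from $1$ to $0$ across the annulus. The result $f$ has finite support, and by eqn (\ref{green}),
\begin{equation}
\tj=\gamma+\nabla f\quad\text{satisfies}\quad
|\tj_e|\le\frac c{1+D(e)},\qquad\|\tj\|^2\le R+c .
\label{flow}
\end{equation}

Divide the bonds and plaquettes into shells
\[
\Sigma_n=\{n^2L_0\le D<(n+1)^2L_0\},\qquad n\ge0 .
\]
Let $k(n)$ be the largest $k$ with $L_k\le\max(n,L_0)$. On $\Sigma_n$ put $\hat b=\hat b_{k(n)}$ and $m=m_1+\dots+m_{k(n)}$. Define $r=\hat b-b-\curl m$. Our estimate of $S$ is
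\begin{equation}
T=\exp\im\big\{(Y,\gamma)+2\pi(\hat b,f)\big\}.
\end{equation}
Since $(m,\gamma)$ is an integer,
\[
T\bar S=\exp\im\big\{(A+2\pi m,\tj)+2\pi(r,f)\big\}=\exp\im\sum_n(X_n'+X_n'').
\]
Here $X'_n$ is the contribution of $\Sigma_n$ to $(A+2\pi m,\tj)$. The variable $X''_n$ is its contribution to $2\pi(r,f)$, reduced to $(-\pi,\pi]$.

We check the hypotheses of eqn (\ref{chain}) for $X_n=X_n'+X_n''$. The pair $(X'_n,X''_n)$ depends only on the $A_e$ within $\max(n+1,L_0)+1$ of $\Sigma_n$. The values of $D$ on $\Sigma_n$ and $\Sigma_{n+2}$ differ by at least $(2n+3)L_0$. So these pairs have the required independence.

Let $\bar n=\max(n,L_1)$, so that $L_{k(n)+1}\ge\bar n$. For $p\in\Sigma_n$, the value $r(p)$ differs from $r_{k(n)}(p)$ only if a bond of $p$ lies in a neighbouring shell with a different level. The difference consists of at most four terms $\pm m_i(e)$ with $L_i\ge\bar n-1$. By (iii) and $\mu\ge20$, we get $\Prob(r(p)\ne0)\le c\bar n^{-19}$. The shell has at most $c(n+1)^3L_0^2\le\bar n^4$ plaquettes, and therefore
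\begin{equation}
\|X_n''\|_3\le c\,\bar n^{-5}.
\label{Xpp}
\end{equation}

Next let $h$ be a finitely supported bond field. Within each class, $(m_i,h)$ is a sum of independent centred variables. Summing over the classes and using (ii) and (iii), we find
\begin{equation}
\|(m_i,h)\|_2\le L_i^{3-\mu/2}\|h\|,\qquad
\|(m_i,h)\|_4\le2L_i^{(11-\mu)/4}\|h\| .
\label{mom}
\end{equation}
Also $\|(A,h)\|_4\le c\sqrt s\,\|h\|$ by eqn (\ref{subg}), and $\sum_{i\ge1}L_i^{(11-\mu)/4}\le\sqrt s$ for small $s$. By eqn (\ref{flow}), the sum of $\tj_e^{\,2}$ over $\Sigma_n$ is at most $c/n$ for $n\ge1$. For $n=0$ it is at most $c\log L_0\le c/(\mu s)$. Hence
\[
\|X_0'\|_3\le c/\sqrt\mu,\qquad\|X_n'\|_3\le c\sqrt{s/n}\quad(n\ge1).
\]
If $\mu$ is large and $s$ is small, eqn (\ref{chain}) applies. Its error term is bounded uniformly in $x$, because $\sum n^{-3/2}$ converges.

Finally we bound the variance. By eqn (\ref{Xpp}) and the independence of non-adjacent shells, the $X_n''$ change it by $O(1)$. The remaining sum is
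\[
\sum_nX_n'=(A,\tj)+2\pi\sum_{i\ge1}(m_i,\tj^{\,(i)}),
\]
where $\tj^{\,(i)}$ is the restriction of $\tj$ to the shells with $k(n)\ge i$. The mean $\Ex A_{e'}m_i(e)$ vanishes unless $e'$ is within $L_i$ of $e$, and its modulus is at most $\pi L_i^{2-\mu}$. So
\[
\big|\Ex\,(A,\tj)(m_i,\tj^{\,(i)})\big|\le\pi L_i^{5-\mu}\|\tj\|^2 .
\]
With the first bound in eqn (\ref{mom}), this gives $\Var\sum_nX_n'\le(v+L_1^{7-\mu})\|\tj\|^2$. Equations (\ref{var}), (\ref{chain}) and (\ref{flow}) now yield
\[
C(x)\ge c\exp\big\{-\big(v+\ee^{-a(1-7/\mu)/s}\big)R\big\}.
\]
We may take $a$ arbitrarily close to $\pi^2/4$ and $\mu$ arbitrarily large. In view of eqn (\ref{green}), this proves eqn (\ref{lower}).

\subsection{Cosine and Villain models}

For the cosine model with $K\ge1$, we have $w(t)\le c\sqrt K\,\ee^{-2Kt^2/\pi^2}$ on $[-\pi,\pi]$. Since $w$ is even, eqn (\ref{subg}) holds with $s=c/K$. Laplace's method gives $v=1/K+1/(2K^2)+O(K^{-3})$. The bound on $\eta_+$ from eqn (\ref{lower}) thus matches eqn (\ref{upXY}), and eqn (\ref{mainXY}) follows.

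For the Villain model, $|A_e|\le|\xi_e|$. Hence $v\le1/K$ and $[\ee^{tA_e}]=[\cosh tA_e]\le\ee^{t^2/2K}$, so we may take $s=1/K$. For every $a<\pi^2/4$ and all large $K$, eqn (\ref{lower}) gives
\[
\eta_+\le\frac1{\pi K}+\frac{\ee^{-aK}}\pi .
\]
Together with eqn (\ref{upV}), this proves eqn (\ref{mainV}).

\section{Summary and discussions}

We have shown that, on the Nishimori line in two dimensions, the spin correlation of the gauge glass obeys two-sided power-law bounds at large $K$. It decays exponentially at small $K$, so the line passes through a phase transition. The transition is visible in the gauge invariant function $C(x)$.

The exact formulas of Ref.~\cite{HN} are consistent with this. They concern a single thermal average of bond variables. By eqn (\ref{iid}) such averages are those of independent bonds, so they cannot detect the transition. The function $C(x)$ contains a product of two thermal averages, and for it the spin wave exponent of the Villain model is never exact. Thus the irrelevance of vortices does not extend to all gauge invariant quantities. It does hold approximately at low temperature, with an error $\exp\{-\pi^2K/4+o(K)\}$ in the exponent. To exponential order this is the fourth root of $\ee^{-\pi^2K}$, the Boltzmann factor of an adjacent vortex pair in the pure Villain model.

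For the cosine model, the harmonic calculation of Ref.~\cite{APV} gives $1/(\pi K)$ for the overlap exponent and $1/(\pi K)+1/(4\pi K^2)$ for the spin exponent on the line. The two correlation functions coincide there, and eqn (\ref{mainXY}) determines their common second-order term.

We have not proved that $\eta_-=\eta_+$, nor located the transition. The lower bound uses the Nishimori condition through eqn (\ref{var}), so it does not decide the question of reentrance below the line.

\end{document}
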